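\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Pol}{{\mathcal P}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tp}{\operatorname{top}}

\begin{document}

\title[Linear extensions of Sobolev functions]
{On linear extensions of Sobolev functions with integrable derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if every function of class $W^{m,1}$ on an open set
$\Omega\subset\R^n$ extends to a function of the same class on $\R^n$, then the
extension can be performed by a bounded linear operator. This answers, for all
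$m$ and $n$, a question of Haj\l asz, Koskela and Tuominen. The same is true
for functions of bounded variation. The proof is based on a quantitative version
of the random retractions that Tymchatyn and Zarichnyi used to extend
pseudometrics.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

An extension problem for a space of functions has two parts: whether each
function can be extended, and whether the extension can be made to depend
linearly on the function. For the Sobolev spaces $W^{m,p}$ the classical
theorems settle both parts at once, under geometric assumptions on the domain;
see Stein \cite{st} and Jones \cite{j}.

Haj\l asz, Koskela and Tuominen \cite{hkt} proved that for $1<p<\infty$ no
geometric assumption is needed to pass from the first part to the second. If
the restriction map $W^{m,p}(\R^n)\to W^{m,p}(\Omega)$ is onto, then it has a
bounded linear right inverse. They showed that such a domain satisfies a measure
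density condition, and for sets with this property an operator of Whitney type
is available (Shvartsman \cite{sh}). The estimates use maximal functions, and in
\cite{hkt} the question was raised whether the conclusion holds for $p=1$.

At this exponent linearity is a real restriction. By a theorem of Peetre
\cite{pe}, the trace map of $W^{1,1}(\R^n)$ onto $L_1(\R^{n-1})$ has no bounded
linear right inverse. The extension theorems for functions of bounded variation
due to Burago and Maz'ya \cite{bm} and to Koskela, Miranda and Shanmugalingam
\cite{kms} treat the level sets of a function separately, and so yield nonlinear
operators. The same is true of the characterization of bounded
$W^{1,1}$-extension domains by Garc\'\i a-Bravo and Rajala \cite{gr}. The
closest positive result that we know is that of Koskela, Rajala and Zhang
\cite{krz}, which concerns $m=1$ and bounded simply connected planar domains.

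In a topological setting, Tymchatyn and Zarichnyi \cite{tz} obtained linear
extensions in the following way. A closed subset $A$ of a compactum $X$ need not
be a retract, but one can select for each $x\in X$ a random point
$f(x)\in L_1([0,1],A)$, equal to $x$ when $x\in A$. Then
\begin{equation}\label{e:tz}
u(\varrho)(x,y)=\int_0^1\varrho(f(x)(t),f(y)(t))\,dt
\end{equation}
extends every pseudometric $\varrho$ from $A$, linearly in $\varrho$. Their
selection is continuous and carries no estimates. We construct a random
retraction of the integer grid onto a subset satisfying the measure density
condition, such that \eqref{e:tz} increases the total length of the edges by at
most a constant factor, for all pseudometrics at once. Applied to
$\varrho(x,y)=|g(x)-g(y)|$, this bounds the variation of a linear extension
of $g$.

Estimates of this type are familiar in the theory of graphs. They hold with a
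nearly logarithmic loss in general and with a constant loss for planar graphs
\cite{ckr,eg}; see \cite{ln} for the Lipschitz counterpart. Our construction
borrows the idea of clusters with well-connected boundary from R\"acke
\cite{ra}, a stopping rule from the proof of Frostman's lemma, and the counting
of short chords over all scales from Cheeger, Kleiner and Naor \cite{ckn}.

Our main result (Theorem \ref{t:main}) answers the question of \cite{hkt}
affirmatively: for every $m\ge1$ and every open set $\Omega\subset\R^n$, if the
restriction map $W^{m,1}(\R^n)\to W^{m,1}(\Omega)$ is onto, then it has a
bounded linear right inverse. The retraction is built in Section \ref{s:ret}. In
Section \ref{s:const} it gives a linear extension whose derivatives of order $m$
are measures, and in Section \ref{s:sob} we remove their singular part.

\section{Preliminaries}\label{s:prelim}

We assume that $n\ge2$, the case of the line being elementary, and fix $m\ge1$.
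Let $I=[0,1]$. By $B(a,r)$ we denote an open Euclidean ball and by $|A|$ the
Lebesgue measure of $A$. Let $\Pol$ be the space of polynomials of degree at most
$m-1$. For $p\in\Pol$, the constant tensor $\nabla^{m-1}p$ is denoted by $\tp p$.

For an open set $U$, the space $BV^m(U)$ consists of the functions
$F\in W^{m-1,1}(U)$ for which $\nabla^mF$ is a finite measure. Its norm is
$\sum_{j<m}\|\nabla^jF\|_{L_1(U)}+|\nabla^mF|(U)$, and $W^{m,1}(U)$ is a closed
subspace. We use the following standard facts: the lower semicontinuity of the
variation on open sets, the Rellich theorem, the Sobolev inequality, and strict
approximation. The last one says that for $F\in BV^m(U)$ there are
$F_i\in W^{m,1}(U)$ such that $F_i\to F$ in $W^{m-1,1}(U)$ and
$\int_U|\nabla^mF_i|\to|\nabla^mF|(U)$. See \cite[Chapter 3]{afp} for $m=1$. The
proof by local mollification is the same for all $m$, since the error terms
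involve only derivatives of order less than $m$.

For a bounded set $A$ of positive measure let $\pi_A\colon L_1(A)\to\Pol$ be the
continuous extension of the orthogonal projection of $L_2(A)$ onto $\Pol$.
Let $B$ be a ball or a cube of diameter $r$, and let $A\subset B$,
$|A|\ge\kappa|B|$. Then the supremum of $|p|$ on $B$ is comparable to its mean
on $A$, for $p\in\Pol$. Hence the Poincar\'e inequality gives
\begin{equation}\label{e:poin}
\|\nabla^j(F-\pi_AF)\|_{L_1(B)}\le C(n,m,\kappa)\,r^{m-j}\,|\nabla^mF|(B),
\qquad 0\le j<m.
\end{equation}

A nonempty measurable set $S$ is called {\em $\theta$-regular} if
$|S\cap B(a,r)|\ge\theta|B(a,r)|$ for all $a\in S$ and $0<r\le1$. It is
{\em globally $\theta$-regular} if this holds for all $r>0$. The closure of a
$\theta$-regular set is $\theta$-regular, and by the Lebesgue density theorem it
differs from $S$ by a null set.

The next lemma and its proof are essentially from \cite{hkt}.

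\begin{lemma}\label{l:dens}
Let $\Omega$ be a nonempty open set such that every $f\in W^{m,1}(\Omega)$ has an
extension in $BV^m(\R^n)$ of norm at most $M\|f\|$. Then $\Omega$ is
$\theta$-regular for some $\theta=\theta(n,m,M)>0$.
\end{lemma}

\begin{proof}
Let $a\in\Omega$, $V(r)=|\Omega\cap B(a,r)|$ and $0<r_0\le1$. Choose
$r_{k+1}<r_k$ with $V(r_{k+1})=V(r_k)/2$, and put $t_k=V(r_k)^{1/n}/r_k$.
Multiply $(z_1-a_1)^{m-1}$ by a standard cutoff that equals $1$ on
$B(a,r_{k+1})$ and vanishes outside $B(a,r_k)$. The Sobolev inequality for the
derivatives of order $m-1$ of an extension of this function gives
$$V(r_{k+1})^{1-1/n}\le CM\,V(r_k)\,r_k^{m-1}(r_k-r_{k+1})^{-m}.$$
Thus $1-r_{k+1}/r_k\le C'(Mt_k)^{1/m}$. Also $t_{k+1}=2^{-1/n}t_kr_k/r_{k+1}$.
If $t_0$ were less than a suitable constant $c(n,m,M)$, induction would give
$t_{k+1}\le2^{-1/(2n)}t_k$. Then $r_k$ would tend to some $r>0$ with $V(r)=0$,
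which is impossible.
\end{proof}

In Sections \ref{s:ret} and \ref{s:const} the constants implied by the sign
$\lesssim$ depend only on $n$, $m$ and $\theta$.

\section{A retraction theorem for cubical sets}\label{s:ret}

A {\em cell} is a closed unit cube of the integer grid. Throughout this section
$S$ is a globally $\theta$-regular union of cells with bounded complement, and
$\delta(z)=\dist(z,S)$.

We consider dyadic cubes $D$ of side $\ell_D\ge1$, with centers $c_D$. The
maximal ones among those with $\delta(c_D)\ge2\sqrt n\,\ell_D$ are the {\em
Whitney cubes}. Let $\W$ consist of the Whitney cubes and of the cells that lie
in none of them. Put $b=5\sqrt n$. On a Whitney cube $W$ we have
$\frac32\sqrt n\,\ell_W\le\delta\le b\ell_W$, and on the other members of $\W$
we have $\delta\le\frac52\sqrt n$. So the sides of two intersecting members of
$\W$ differ by a factor of at most $2$.

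Suppose that a number $\gamma_W\in[0,1]$ is given for each $W\in\W$ with
$W\not\subset S$. (For $m=1$ only the case $\gamma_W=0$ is needed.) We form a
weighted graph. Its vertices are the cells and one new point $t_W$ for each such
$W$. Two cells $x,y$ with a common face are joined by an edge of weight
$w_{xy}=1$, which we identify with that face. Every cell of $W$ is joined to
$t_W$ by an edge of weight $\gamma_W/\ell_W$. Let $T$ consist of the cells of $S$
and the points $t_W$. The {\em energy} of a pseudometric $\varrho$ on the set of
vertices is
$$\E(\varrho)=\sum_{\text{edges }xy}w_{xy}\,\varrho(x,y).$$

Almost every point of $\R^n$ lies in a unique cell. So we may regard $\varrho$
as a pseudometric on $\R^n$, and an absolutely continuous probability measure as
a measure on the set of cells. For probability measures $\alpha,\alpha'$ put
$\varrho(\alpha,\alpha')=\iint\varrho\,d\alpha\,d\alpha'$. This quantity
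satisfies the triangle inequality. Let $\nu=\nu_\varrho$ be the measure carried
by the faces which on the face $xy$ equals $\varrho(x,y)$ times the area. Then
$\nu(\R^n)\le\E(\varrho)$.

\begin{lemma}\label{l:conv}
Let $U$ be an open convex set of diameter $\lesssim\ell$, and let
$\alpha,\alpha'$ be probability measures on $U$ with densities
$\lesssim\ell^{-n}$. Then $\ell^{n-1}\varrho(\alpha,\alpha')\lesssim\nu(U)$.
\end{lemma}

\begin{proof}
For almost all $z,v$, the number $\varrho(z,z+v)$ is at most the sum of
$\varrho(x,y)$ over the faces crossed by the segment $[z,z+v]$. Its integral over
$\{z\mid z,z+v\in U\}$ is therefore at most $|v|\nu(U)$. Now integrate over
$|v|\lesssim\ell$.
\end{proof}

A {\em hub} of a dyadic cube $D$ of side $\ell$ is a point $h_D$ such that
$$|h_D-c_D|\le b\ell,\qquad 2\ell\le\delta(h_D)\le b\ell.$$
For instance, the center of a Whitney cube is a hub of it. Let $\beta_D$ be the
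uniform probability measure on $B(h_D,\ell)$. With a constant $\Lambda\ge8+b$
that is fixed in the next lemma, put
$$Z_D=\{z\in B(h_D,(\Lambda+3b)\ell)\mid\delta(z)\ge\ell/2\}.$$
The function $\delta$ is comparable to $\ell$ on $Z_D$. Hence, for any family of
distinct cubes with one hub each, the sets $Z_D$ have bounded overlap, and
\begin{equation}\label{e:over}
\sum_D\nu(Z_D)\lesssim\nu(\R^n).
\end{equation}

We call the hub {\em enclosed} if it belongs to the convex hull of
$S\cap\overline B(h_D,\Lambda\ell)$, and {\em exposed} otherwise. For an exposed
hub we fix a unit vector $e_D$ such that $\langle a-h_D,e_D\rangle<0$ for all
$a\in S\cap\overline B(h_D,\Lambda\ell)$.

\begin{lemma}\label{l:link}
One can choose $\Lambda=\Lambda(n,\theta)$ so that the following holds. Let $D$
and $D'$ be children, possibly equal, of a dyadic cube $D^+$. Suppose that they
have side $\ell$ and exposed hubs. Then $h_{D^+}=h_{D'}+4\ell e_{D'}$ is a hub of
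$D^+$, and
$$\ell^{n-1}\varrho(\beta_D,\beta_{D^+})\lesssim\nu(Z_D).$$
\end{lemma}

\begin{proof}
The ball $B(h_{D^+},4\ell)$ misses $S$. Moreover $\delta(h_{D^+})\le(b+4)\ell$
and $|h_{D^+}-c_{D^+}|\le(b+4+\sqrt n/2)\ell$. Both bounds are at most $2b\ell$,
so $h_{D^+}$ is a hub.

Let $U=\{z\in B(h_D,(\Lambda-1)\ell)\mid\langle z-h_D,e_D\rangle>\ell/2\}$, and
define $U'$ in the same way from $D'$. Since $|h_D-h_{D'}|\le3b\ell$, these
convex sets lie in $Z_D$. Let $a$ be a point of $S$ nearest to $h_D$. The sets
$U$, $U'$ and $S\cap B(a,\Lambda\ell)$ lie in $B(h_D,(\Lambda+3b)\ell)$, and the
third misses the first two. Take $|B(0,\Lambda\ell)|$ as the unit of volume and
let $\Lambda\to\infty$. Then $U$ and $U'$ have volume $\frac12-o(1)$, the third
set has volume at least $\theta$, and the containing ball has volume $1+o(1)$.
So we can fix $\Lambda$ such that $|U\cap U'|\ge\ell^n$.

We pass from $\beta_D$ to the uniform measure on $B(h_D,\ell)\cap U$, then to the
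uniform measure on $U\cap U'$, and then to $\beta_{D^+}$, which is carried by
$U'$. Lemma \ref{l:conv} applies to these steps in the sets $B(h_D,\ell)$, $U$
and $U'$ respectively.
\end{proof}

\begin{lemma}\label{l:encl}
For a finite family of distinct dyadic cubes $D$ with enclosed hubs there are
finitely supported probability measures $\mu_D$ on the cells of $S$ such that,
for every $\varrho$,
$$\sum_D\ell_D^{n-1}\varrho(\beta_D,\mu_D)\lesssim\E(\varrho).$$
\end{lemma}

\begin{proof}
Let $A$ be a union of cells not contained in $S$, and let $L$ be the number of
faces in its boundary. We claim that
\begin{equation}\label{e:cut}
\sum_D\ell_D^{n-1}\beta_D(A)\lesssim L.
\end{equation}
For $z\in A$ and a unit vector $\omega$, let $\lambda(z,\omega)$ be the length of
the component of $A\cap(z+\R\omega)$ that contains $z$. The integral of
$1/\lambda$ over each nondegenerate component equals $1$. Hence
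\begin{equation}\label{e:chord}
\int_{S^{n-1}}\int_A\frac{dz\,d\omega}{\lambda(z,\omega)}\lesssim L.
\end{equation}

Fix $D$ and write $\ell=\ell_D$, $\Lambda'=2\Lambda+2$. By Carath\'eodory's
theorem, $h_D$ is a convex combination $\sum_{i=0}^n\alpha_ia_i$ of points of
$S\cap\overline B(h_D,\Lambda\ell)$, and we may assume $\alpha_0\ge1/(n+1)$. Let
$Y_i$ be independent random points, uniform in $S\cap B(a_i,\ell)$, and let
$$X_k=\frac{\alpha_0Y_0+\dots+\alpha_kY_k}{\alpha_0+\dots+\alpha_k}.$$
All these points lie in $B(h_D,\Lambda'\ell/2)$ and have densities
$\lesssim\ell^{-n}$. Also $X_n\in B(h_D,\ell)$. Let $\nu_A$ be the area measure
on $\partial A$. Lemma \ref{l:conv} for the pseudometric $|1_A(z)-1_A(z')|$ gives
$$\ell^{n-1}\beta_D(A)\lesssim\ell^{n-1}\mathbb P(X_n\in A)+\nu_A(Z_D).$$

Almost surely no $Y_i$ belongs to $A$, and $X_0=Y_0$. So if $X_n\in A$, then
there is $k\ge1$ such that $X_k\in A$ and $X_{k-1},Y_k\notin A$. Put
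$v=Y_k-X_{k-1}$. Since $X_k\in[X_{k-1},Y_k]$, we get
$\lambda(X_k,v/|v|)\le|v|\le\Lambda'\ell$. The linear map
$(X_{k-1},Y_k)\mapsto(X_k,v)$ preserves volume, so the pair $(X_k,v)$ has density
$\lesssim\ell^{-2n}$. Thus
$$\ell^{n-1}\mathbb P(X_n\in A)\lesssim\frac1\ell\int_{S^{n-1}}
\int_{A\cap B(h_D,\Lambda'\ell)}1_{\{\lambda(z,\omega)\le\Lambda'\ell\}}
\,dz\,d\omega.$$
For a fixed $\ell$ these balls have bounded overlap. The sum of $1/\ell$ over the
dyadic numbers $\ell\ge\lambda/\Lambda'$ is at most $2\Lambda'/\lambda$. Now
\eqref{e:cut} follows from \eqref{e:chord} and \eqref{e:over}.

Give each cell $x\not\subset S$ the supply $s(x)=\sum_D\ell_D^{n-1}\beta_D(x)$.
By \eqref{e:cut} and the max-flow min-cut theorem, all the supply can be sent to
the cells of $S$ with a flow $\lesssim1$ through each face. Decompose the flow
into paths, and let $\kappa_x$ be the distribution of the end of a path that
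starts at $x$. The triangle inequality along the paths gives
$\sum_xs(x)\varrho(x,\kappa_x)\lesssim\E(\varrho)$. Put
$\mu_D=\sum_x\beta_D(x)\kappa_x$. Then
$$\varrho(\beta_D,\mu_D)\le\varrho(\beta_D,\beta_D)+
\sum_x\beta_D(x)\varrho(x,\kappa_x),$$
and the first term is handled by Lemma \ref{l:conv} and \eqref{e:over}.
\end{proof}

\begin{thm}\label{t:ret}
One can assign to every vertex $x$ a step function $f(x)\colon I\to T$ so that
\begin{enumerate}
\item[(1)] $f(x)\equiv x$ for $x\in T$;
\item[(2)] $f$ is constant on the cells of each $W\in\W$;
\item[(3)] the operator \eqref{e:tz} satisfies
$\E(u(\varrho))\le C(n,\theta)\,\E(\varrho)$ for every pseudometric $\varrho$ on
the set of vertices.
\end{enumerate}
\end{thm}

\begin{proof}
We divide the vertices into {\em clusters}. Each cluster $K$ gets a size
$\ell_K$, a probability measure $\beta_K$, and a finitely supported probability
measure $\mu_K$ on $T$. None of these depends on $\varrho$. For a set $O$ of
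vertices, $\partial O$ denotes the set of edges $xy$ with $x\in O$, $y\notin O$.

Step 1). {\em The clusters.} Each point $t_W$, and each cell that lies in no
Whitney cube, forms an {\em initial} cluster $K=\{x\}$. For it $\ell_K=1$ and
$\beta_K$ is the unit mass at $x$. The measure $\mu_K$ is the unit mass at $x$ if
$x\in T$, and at a nearest cell of $S$ otherwise.

Next we go through the dyadic cubes $D$ that are not properly contained in a
Whitney cube, in the order of increasing side. Each of them receives a set $O_D$
of its cells and, if $O_D\ne\emptyset$, a hub. Some of them are declared {\em
active}. If $D$ is a Whitney cube, then $O_D$ consists of all its cells and
$h_D=c_D$. If $D$ is any other cell, then $O_D=\emptyset$. In the remaining case
$O_D$ is the union of the sets $O_{D'}$ over the active children $D'$ of $D$,
and $h_D$ is obtained from one of these children by Lemma \ref{l:link}.

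Let $O_D\ne\emptyset$ and $\ell=\ell_D$. Call an edge $xy\in\partial O_D$ {\em
old} if $y$ belongs to an initial cluster or to a cluster of size less than
$\ell$. Let $k_D$ be the total weight of the old edges. There are three cases.
\begin{itemize}
\item If $k_D\ge4n\ell^{n-1}$, then $O_D$ becomes a {\em heavy} cluster $K$. We
put $\mu_K=k_D^{-1}\sum_{xy\text{ old}}w_{xy}\mu_{K(y)}$, where $K(y)$ is the
cluster of $y$.
\item If $k_D<4n\ell^{n-1}$ and $h_D$ is enclosed, then $O_D$ becomes an {\em
enclosed} cluster $K$.
\item Otherwise $D$ is active.
\end{itemize}
In the first two cases $\ell_K=\ell$ and $\beta_K=\beta_D$. Since $\delta$ is
bounded, large cubes have no hubs, and so every cell ends in a cluster. The
partition does not depend on the measures $\mu_K$. Once it is complete, we obtain
these measures for the enclosed clusters from Lemma \ref{l:encl}, and then for
the heavy ones from the formula above, by induction on the size.

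By induction, every cell of $D$ outside $O_D$ lies in an initial cluster or in a
cluster of size less than $\ell_D$. So all the other cells adjacent to $O_D$ are
outside $D$, and they are joined to $O_D$ by at most $2n\ell_D^{n-1}$ faces. In
particular, $w(\partial O_D)\le6n\ell_D^{n-1}$ if $D$ is active. Summing over
children, we obtain
\begin{equation}\label{e:per}
w(\partial O_D)\le12n\,\ell_D^{n-1}
\end{equation}
for every $D$; for a Whitney cube the left side is at most $(2n+1)\ell_D^{n-1}$.

Step 2). {\em A trace inequality.} Fix $\varrho$ of finite energy. We show that
\begin{equation}\label{e:trace}
\tau:=\sum_K\sum_{xy\in\partial K}w_{xy}\,\varrho(x,\beta_K)\lesssim\E(\varrho).
\end{equation}
Initial clusters contribute nothing. For any other cluster $K$ and
$xy\in\partial K$, the cell $x$ lies in a Whitney cube $W$. There is a chain
$W=D_0\subset\dots\subset D_j$ of successive parents in which
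$D_0,\dots,D_{j-1}$ are active and $K=O_{D_j}$. The edge $xy$ belongs to every
$\partial O_{D_i}$. Hence, by \eqref{e:per},
$$\tau\le\sum_{W\text{ Whitney}}\ \sum_{xy\in\partial O_W}w_{xy}\,
\varrho(x,\beta_W)+12n\sum_{D\text{ active}}\ell_D^{n-1}
\varrho(\beta_D,\beta_{D^+}).$$
The second sum is $\lesssim\E(\varrho)$ by Lemma \ref{l:link} and \eqref{e:over}.

In the first sum, let $\alpha_W$ be the uniform measure on $W$. The edges leading
to $t_W$ contribute at most $\ell_W^{n-1}\varrho(\alpha_W,\beta_W)$. For a face
$xy$, compare $x$ with a uniformly chosen cell of the row of $W$ that starts at
$x$ and is perpendicular to this face. This shows that the faces on one side of
$W$ contribute at most $\nu(W)+\ell_W^{n-1}\varrho(\alpha_W,\beta_W)$. Lemma
\ref{l:conv} in the ball $B(c_W,\sqrt n\,\ell_W)\subset Z_W$ bounds these
quantities by a multiple of $\nu(Z_W)$. This proves \eqref{e:trace}.

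Step 3). {\em The errors.} Put $\e_K=\ell_K^{n-1}\varrho(\beta_K,\mu_K)$. Only
finitely many of these numbers are nonzero. Their sum over the enclosed clusters
is $\lesssim\E(\varrho)$ by Lemma \ref{l:encl}. The same holds for the initial
clusters, because an initial cell is joined to a nearest cell of $S$ by a path of
bounded length. If $K$ is heavy, then
$$\e_K\le\frac1{4n}\sum_{xy\text{ old}}w_{xy}\bigl[\varrho(\beta_K,x)+
\varrho(x,y)+\varrho(y,\beta_{K(y)})+\varrho(\beta_{K(y)},\mu_{K(y)})\bigr].$$
We sum this over the heavy clusters. The last term vanishes if $y=t_W$. Any
other cluster $K'$ occurs as $K(y)$ only for faces on the boundary of its own
cube, and hence with total weight at most $2n\ell_{K'}^{n-1}$. Thus
$$\sum_{K\text{ heavy}}\e_K\le\frac{\tau+\E(\varrho)}{4n}+\frac12\sum_K\e_K,$$
and therefore $\sum_K\e_K\lesssim\E(\varrho)$.

Step 4). {\em The retraction.} For each $K$ choose a step function $I\to T$ with
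distribution $\mu_K$. Only finitely many of them are nonconstant, and we can make
them independent. Let $f(x)$ be the function chosen for the cluster of $x$.
Properties (1) and (2) are clear. We have $u(\varrho)(x,y)=0$ within a cluster.
If $x\in K$ and $y\in K'\ne K$, then
\begin{align*}
u(\varrho)(x,y)=\varrho(\mu_K,\mu_{K'})\le{}&\varrho(\mu_K,\beta_K)+
\varrho(\beta_K,x)+\varrho(x,y)\\
&+\varrho(y,\beta_{K'})+\varrho(\beta_{K'},\mu_{K'}).
\end{align*}
By \eqref{e:per},
$\E(u(\varrho))\le12n\sum_K\e_K+\tau+\E(\varrho)\lesssim\E(\varrho)$.
\end{proof}

\section{Construction}\label{s:const}

We keep the set $S$ and the family $\W$ of Section \ref{s:ret} until the end of
Proposition \ref{p:cub}. Write $W\sim W'$ if $W,W'\in\W$ intersect; the case
$W=W'$ is included. We give $\Pol$ the Euclidean norm
$$|p|_W^2=\sum_{j<m}\ell_W^{2(j-m+1)}|\nabla^jp(c_W)|^2.$$
These norms are comparable for $W\sim W'$.

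Let $F$ be a smooth function on $\R^n$ with $\int|\nabla^mF|<\infty$, and let
$P_W=\pi_WF$. Apply \eqref{e:poin} in the concentric cube $\frac54W$ and in $W'$,
using their intersection as an intermediate set $A$. Since the cubes $\frac54W$
have bounded overlap, we get
\begin{equation}\label{e:true}
\sum_{W\sim W'}\ell_W^{n-1}|P_W-P_{W'}|_W\lesssim\int|\nabla^mF|.
\end{equation}
We shall find polynomials with the same property that depend only on $F|S$, and
linearly. The points of $S$ that are visible from $W$ determine $P_W$ up to at
most one parameter, and Theorem \ref{t:ret} supplies that parameter.

Let $a_W$ be a point of $S$ nearest to $c_W$. Choose independent points $X$ and
$Y$, uniform in $W$ and in $S\cap B(a_W,\ell_W)$ respectively. Let $\sigma_W$ be
the distribution of the first point of $S$ on the segment from $X$ to $Y$. Define
the seminorms
$$N^0_W(F)=\int\sum_{j\le m-2}\ell_W^{j-m+1}|\nabla^jF|\,d\sigma_W,\qquad
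N_W(F)=\sum_{W'\sim W}N^0_{W'}(F).$$
They depend only on $F|S$. For $m=1$ they vanish and the next two lemmas are
trivial. Put $\e_W=N_W(F-P_W)$.

\begin{lemma}\label{l:vis}
$\sum_W\ell_W^{n-1}\e_W\lesssim\int|\nabla^mF|$.
\end{lemma}

\begin{proof}
By \eqref{e:true}, it suffices to prove this with $N^0_W(F-P_W)$ in place of
$\e_W$. Write $\ell=\ell_W$, and let $T_X\in\Pol$ be the Taylor polynomial of $F$
at $X$. By \eqref{e:poin}, the expectation of $\ell^{n-1}|T_X-P_W|_W$ is
$\lesssim\int_W|\nabla^mF|$. So it remains to estimate $F-T_X$.

Let $\omega$ be the direction of $Y-X$. The pair $(X,\omega)$ has density
$\lesssim\ell^{-n}$ on $W\times S^{n-1}$. The first point of $S$ is $z=X+r\omega$,
where $r=r(X,\omega)\lesssim\ell$. For $j\le m-2$, Taylor's formula gives
$$\ell^{j-m+1}|\nabla^j(F-T_X)(z)|\lesssim
\frac1\ell\int_0^rt\,|\nabla^mF(z-t\omega)|\,dt.$$
We take expectations, multiply by $\ell^{n-1}$, use $\ell^{-2}\lesssim r^{-2}$,
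and sum over $W$. The result is at most a multiple of
$$\int_{S^{n-1}}\int_{\R^n\setminus S}\frac1{r^2}\int_0^r
t\,|\nabla^mF(z-t\omega)|\,dt\,dX\,d\omega.$$
Fix $\omega$ and a line parallel to it. While $X$ runs over a component of the
complement of $S$ in this line, $z$ stays fixed and $r$ is the distance from $X$
to $z$. Since $\int_t^\infty r^{-2}dr=1/t$, the component contributes at most the
integral of $|\nabla^mF|$ over it. The lemma follows.
\end{proof}

\begin{lemma}\label{l:rank}
If $p,q\in\Pol$ and $|q|_W=1$, then, in the norm $|\cdot|_W$,
$$\dist(p,\R q)\lesssim N^0_W(p)+N^0_W(q)\,|p|_W.$$
\end{lemma}

\begin{proof}
Let $m\ge2$, and rescale so that $\ell_W=1$, $c_W=0$. The measure $\sigma_W$ is
carried by a fixed ball. It gives mass $\lesssim\e$ to the $\e$-neighborhood of
any affine subspace of dimension $n-2$. Indeed, project along this subspace, so
that it becomes the origin of a plane. The images of $X$ and $Y$ are independent,
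bounded, and have bounded densities. If the image of $X$ is at distance $s$ from
the origin, then the segment comes within $\e$ of the origin with conditional
probability $\lesssim\e/s$, and $1/s$ is locally integrable in the plane.

We claim that there is $c=c(n,m,\theta)>0$ such that every two-dimensional
subspace of $\Pol$ contains a unit vector with $N_W^0\ge c$. Otherwise, by
compactness, there are a probability measure $\sigma$ that charges no affine
subspace of dimension $n-2$ and a two-dimensional space of polynomials whose
derivatives of order at most $m-2$ vanish on the support of $\sigma$. Such a
polynomial $p$ is determined by $\tp p$. Since $\nabla^{m-2}p$ is affine, the
contraction of $\tp p$ with the difference of any two points of the support is
zero. These differences span a space of dimension at least $n-1$. So the
symmetric tensors $\tp p$ lie in a space of dimension at most one, a
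contradiction.

If $N^0_W(q)\ge c/2$, the lemma is obvious. Otherwise the claim shows that
$N^0_W(p')\ge(c/2)|p'|_W$ for every $p'$ orthogonal to $q$. Apply this to the
component of $p$ orthogonal to $q$.
\end{proof}

\begin{prop}\label{p:cub}
There is a smooth function $\widetilde F$, which depends linearly on $F$ and only
on $F|S$, such that
$$\int|\nabla^m\widetilde F|+\int_S|\widetilde F-F|\lesssim\int|\nabla^mF|.$$
\end{prop}

\begin{proof}
Let $q_W$ minimize $N_W$ on the unit sphere of $|\cdot|_W$, and let
$\gamma_W=\min\{1,N_W(q_W)\}$. By this choice and Lemma \ref{l:rank},
\begin{equation}\label{e:gam}
\gamma_W|p|_W\le N_W(p),\qquad \dist(p,\R q_W)\lesssim N_W(p),\qquad p\in\Pol.
\end{equation}
A $k$-dimensional subspace of a normed space is the range of a projection of norm
at most $k$. We apply this to the image of $\Pol$ in the space of smooth
functions modulo the kernel of $N_W$, and lift the projection linearly to $\Pol$.
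This gives $\widehat P_W\in\Pol$, depending linearly on $F$ and only on $F|S$,
with
\begin{equation}\label{e:hat}
N_W(\widehat P_W-P_W)\lesssim\e_W.
\end{equation}

Take $f$ from Theorem \ref{t:ret} with the weights $\gamma_W$. Put
$g(x)=\tp\pi_xF$ for a cell $x$, put $g(t_W)=\tp\widehat P_W$, and let
$\varrho(x,y)=|g(x)-g(y)|$. As in \eqref{e:true}, the faces contribute
$\lesssim\int|\nabla^mF|$ to $\E(\varrho)$. By \eqref{e:poin} we have
$\sum_{x\subset W}|g(x)-\tp P_W|\lesssim\ell_W\int_W|\nabla^mF|$. So, by
\eqref{e:gam} and \eqref{e:hat}, the edges leading to $t_W$ contribute
$\lesssim\int_W|\nabla^mF|+\ell_W^{n-1}\e_W$. Thus
$\E(\varrho)\lesssim\int|\nabla^mF|$ by Lemma \ref{l:vis}. Define
$$G_W=\int_0^1g(f(x)(t))\,dt\quad(x\subset W),\qquad v_W=G_W-\tp P_W.$$
The tensor $G_W$ depends linearly on $F|S$, and $v_W=0$ for $W\subset S$. Two
intersecting members of $\W$ are joined by a chain of members through a common
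point in which consecutive ones share a face. Hence the bound for
$\E(u(\varrho))$, together with \eqref{e:gam}, \eqref{e:hat} and Lemma
\ref{l:vis}, gives
\begin{equation}\label{e:G}
\sum_{W\sim W'}\ell_W^{n-1}|G_W-G_{W'}|+\sum_W\gamma_W\ell_W^{n-1}|v_W|
\lesssim\int|\nabla^mF|.
\end{equation}

Expanding $p$ at the points of the support of $\sigma_W$, we see that
$|p|_W\lesssim|\tp p|+N^0_W(p)$. So there is a constant $c_0\in(0,1)$ such that
$\gamma_W\le c_0$ implies $|\tp q_W|\ge c_0$. Define linear maps from tensors to
polynomials by
$$M_Wv=\frac{\langle v,\tp q_W\rangle}{|\tp q_W|^2}\,q_W\quad
\text{if }\gamma_W\le c_0,\qquad M_W=0\quad\text{otherwise}.$$
With respect to $|\cdot|_W$ we have $\|M_W\|\lesssim1$, and
\begin{equation}\label{e:M}
\|M_W-M_{W'}\|\lesssim\gamma_W+\gamma_{W'}\qquad(W\sim W').
\end{equation}
This needs a proof only when $\gamma_W+\gamma_{W'}$ is small. Then
$N^0_W(q_{W'})\le N_{W'}(q_{W'})=\gamma_{W'}$, so Lemma \ref{l:rank} gives
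$\dist(q_{W'},\R q_W)\lesssim\gamma_W+\gamma_{W'}$. The formula for $M_W$ is
unchanged when $q_W$ is multiplied by a nonzero scalar, and it is Lipschitz in
$q_W$ on bounded sets where $|\tp q_W|$ is bounded below. This proves
\eqref{e:M}.

Now put
$$p_W=\widehat P_W+M_W(G_W-\tp\widehat P_W).$$
Then $p_W-P_W=M_Wv_W+r_W$, where $r_W=p-M_W\tp p$ for $p=\widehat P_W-P_W$. We
have $|r_W|_W\lesssim\e_W$. If $\gamma_W>c_0$, this follows from \eqref{e:hat} and
the first inequality in \eqref{e:gam}. Otherwise it follows from \eqref{e:hat}
and the second one, because the bounded map $p\mapsto p-M_W\tp p$ annihilates
$q_W$. Since $|v_W-v_{W'}|\le|G_W-G_{W'}|+|P_W-P_{W'}|_W$, we obtain from
\eqref{e:M} that
\begin{align*}
|p_W-p_{W'}|_W\lesssim{}&|P_W-P_{W'}|_W+|G_W-G_{W'}|\\
&+\gamma_W|v_W|+\gamma_{W'}|v_{W'}|+\e_W+\e_{W'}
\end{align*}
for $W\sim W'$. By \eqref{e:true}, \eqref{e:G} and Lemma \ref{l:vis},
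\begin{equation}\label{e:pp}
\sum_{W\sim W'}\ell_W^{n-1}|p_W-p_{W'}|_W\lesssim\int|\nabla^mF|.
\end{equation}

Let $(\varphi_W)$ be a smooth partition of unity subordinate to the cubes
$\frac54W$, with $|\nabla^j\varphi_W|\lesssim\ell_W^{-j}$ for $j\le m$. Put
$\widetilde F=\sum_W\varphi_Wp_W$. On $W$ we have
$\widetilde F=p_W+\sum_{W'\sim W}\varphi_{W'}(p_{W'}-p_W)$. So
$\int|\nabla^m\widetilde F|$ is at most a multiple of the left side of
\eqref{e:pp}. If $W\subset S$, then $\ell_W=1$ and $p_W-P_W=r_W$, so
$$\int_W|\widetilde F-F|\lesssim\int_W|\nabla^mF|+\e_W+
\sum_{W'\sim W}|p_W-p_{W'}|_W.$$
Summation over $W\subset S$ finishes the proof.
\end{proof}

We now pass from cubical sets to arbitrary ones.

\begin{thm}\label{t:bv}
Let $S\subset\R^n$ be a $\theta$-regular set. There is a linear operator
$\Pi\colon BV^m(\R^n)\to BV^m(\R^n)$ of norm at most $C(n,m,\theta)$ such that
$\Pi F=F$ almost everywhere on $S$ and $\Pi F$ depends only on $F|S$.
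\end{thm}

\begin{proof}
We may assume that $S$ is closed. Suppose first that its complement lies in
$Q=(-1,1)^n$ and that $S$ is globally $\theta$-regular.

Consider the grid of mesh $s=2^{-k}$, and let $S_s$ be the union of its closed
cubes that meet $S$. This set is globally regular, with a constant depending only
on $n$ and $\theta$. For a grid cube $x$ let $B_x$ be the concentric ball of
radius $3\sqrt n\,s$. Put $A_x=S\cap B_x$ if $x$ intersects $S_s$, and $A_x=B_x$
otherwise. Then $|A_x|\gtrsim|B_x|$. Take a standard smooth partition of unity
$(\varphi_x)$ subordinate to the cubes $\frac54x$, and let
$F_s=\sum_x\varphi_x\pi_{A_x}F$. The function $F_s|S_s$ depends only on $F|S$. By
\eqref{e:poin},
$$\int|\nabla^mF_s|+s^{-m}\int|F_s-F|\lesssim|\nabla^mF|(\R^n).$$
Apply Proposition \ref{p:cub}, rescaled, to $F_s$ and $S_s$, and denote the
resulting function by $\Pi_sF$. It depends linearly on $F|S$, and
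$$\int|\nabla^m\Pi_sF|+s^{-m}\int_S|\Pi_sF-F|\lesssim|\nabla^mF|(\R^n).$$
By \eqref{e:poin} with $B=2Q$ and $A=2Q\setminus Q$, we get
$\|\Pi_sF\|_{L_1(\R^n)}\lesssim\|F\|$. The intermediate derivatives are then
bounded by \eqref{e:poin} on unit cubes. So the functions $\Pi_sF$ have norms
$\lesssim\|F\|$ in $BV^m(\R^n)$, and they form a relatively compact set in
$L_{1,\mathrm{loc}}$. Their limit $\Pi F$ along a fixed free ultrafilter on the
indices $k$ has the required properties.

In general, put $S_i=S\cup(\R^n\setminus(i+Q))$ for $i\in\Z^n$. These sets are
globally regular, with a constant depending only on $n$ and $\theta$. Let $\Pi^i$
be the corresponding operators. Take a smooth partition of unity formed by the
integer translates $\psi_i$ of a function supported in $Q$, and put
$\Pi F=\sum_i\Pi^i(\psi_iF)$. The $i$th term vanishes outside $i+Q$, depends only
on $F|S$, and has norm $\lesssim\|\psi_iF\|$.
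\end{proof}

In particular, if every function in $BV^m(\Omega)$ extends to a function in
$BV^m(\R^n)$, then there is a bounded linear extension operator
$BV^m(\Omega)\to BV^m(\R^n)$. This follows from the open mapping theorem, Lemma
\ref{l:dens} and Theorem \ref{t:bv}.

\section{Operators preserving Sobolev functions}\label{s:sob}

The measure $\nabla^m\Pi F$ may have a singular part even if $F$ is smooth, so
Theorem \ref{t:bv} does not yet answer our question. We shall remove this part
for functions that belong, near the boundary, to a given finite-dimensional
space. Then we expand an arbitrary function, linearly, into an absolutely
convergent series of such functions.

In this section $\Omega$ is an open set with nonempty boundary, and
$Y=W^{m,1}(\Omega)$ has the norm $\|\cdot\|$. We assume that every $f\in Y$ has an
extension in $W^{m,1}(\R^n)$ of norm at most $M\|f\|$. The implied constants
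depend on $n$, $m$ and $M$. By Lemma \ref{l:dens}, $\Omega$ is regular, and so
$|\partial\Omega|=0$. Theorem \ref{t:bv} gives a linear extension operator
$Y\to BV^m(\R^n)$ of norm $\lesssim1$, which we again denote by $\Pi$. By the
Rellich theorem applied to extensions, bounded subsets of $Y$ are relatively
compact in $W^{m-1,1}(\Omega\cap B)$ for every ball $B$. Put
$$d(z)=\dist(z,\partial\Omega),\qquad U_r=\{z\in\R^n\mid d(z)<r\}.$$

\begin{lemma}\label{l:fin}
Let $Y_0$ be a linear subspace of $Y$. Suppose that, for some $\eta>0$, the
restrictions of its elements to $\Omega\cap U_\eta$ form a finite-dimensional
space. Then there is a linear extension operator $L\colon Y_0\to W^{m,1}(\R^n)$
of norm $\lesssim1$.
\end{lemma}

\begin{proof}
By extending a basis of the space of restrictions, we get a bounded linear map
$J\colon Y_0\to W^{m,1}(\R^n)$ of finite rank with $Jg=g$ on $\Omega\cap U_\eta$.
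Since $|\partial\Omega|=0$, there is $r<\min\{1,\eta/2\}$ such that
$\int_{U_{2r}}|\nabla^mJg|\le\|g\|$ for all $g\in Y_0$.

Cover $U_r$ by balls of radius $2r$, centered on $\partial\Omega$, with bounded
overlap. The function $Jg-\Pi g$ vanishes on the part of each ball that lies in
$\Omega$. Hence \eqref{e:poin} gives
$$\|\nabla^j(Jg-\Pi g)\|_{L_1(U_r)}\lesssim r^{m-j}\|g\|,\qquad j<m.$$
Let $Hg$ be the convolution of $\Pi g$ with a smooth compactly supported kernel
at scale $r$, with integral $1$ and vanishing moments of orders $1,\dots,m-1$.
Then $Hg$ has norm $\lesssim\|g\|$ in $W^{m,1}(\R^n)$. By Taylor's formula,
$\|\nabla^j(Hg-\Pi g)\|_{L_1}\lesssim r^{m-j}\|g\|$ for $j<m$. Therefore
\begin{equation}\label{e:JH}
\|\nabla^j(Jg-Hg)\|_{L_1(U_r)}\lesssim r^{m-j}\|g\|,\qquad j\le m.
\end{equation}

Take a smooth function $\zeta$ that equals $1$ on $\overline\Omega$, vanishes
outside $\Omega\cup U_r$, and satisfies $|\nabla^j\zeta|\lesssim r^{-j}$ for
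$j\le m$. Put $Lg=g$ on $\Omega$ and $Lg=Hg+\zeta(Jg-Hg)$ elsewhere. The second
formula is valid on all of $U_\eta$, so $Lg$ is locally of class $W^{m,1}$. By
\eqref{e:JH}, its norm is $\lesssim\|g\|$.
\end{proof}

For $0<r\le1/3$ choose a maximal $r$-separated set $\{a_i\}\subset\partial\Omega$
and let $B_i=B(a_i,3r)$. Choose smooth functions $\varphi_i\ge0$ supported in
$B_i$, with $|\nabla^j\varphi_i|\lesssim r^{-j}$ for $j\le m$, such that
$\chi_r=\sum_i\varphi_i$ is at most $1$ and equals $1$ on $U_r$. Define
$$R_rf=\sum_i\varphi_i\,(f-\pi_{\Omega\cap B_i}f),\qquad f\in Y.$$
This function depends only on the restriction of $f$ to $\Omega\cap U_{3r}$. By
\eqref{e:poin}, $\|R_rf\|\lesssim\int_{U_{3r}}|\nabla^mF|$ for every extension
$F\in W^{m,1}(\R^n)$ of $f$. Consequently,
\begin{equation}\label{e:R}
\|R_rf\|\lesssim\|f\|,\qquad\lim_{r\to0}\|R_rf\|=0.
\end{equation}

Let $\psi$ be one of the functions $\psi_i$ from the proof of Theorem \ref{t:bv},
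and let $Q$ be an open cube containing its support. For $\eta,\e>0$ put
$$[f]_{\eta,\e}=\int_{\Omega\cap U_\eta}|\nabla^mf|+\e\|f\|.$$

\begin{lemma}\label{l:near}
For all $\eta,\e>0$ there is $r(\eta,\e)\in(0,1/3]$ such that
$\|R_r(\psi f)\|\lesssim[f]_{\eta,\e}$ for all $r\le r(\eta,\e)$ and $f\in Y$.
\end{lemma}

\begin{proof}
Take a smooth function $\xi\colon\R^n\to I$ with bounded derivatives, equal to
$1$ on $U_{\eta/2}$ and to $0$ outside $U_\eta$. The set
$\mathcal A=\{f\mid[f]_{\eta,\e}\le1\}$ is bounded in $Y$. For
$f,f'\in\mathcal A$ the Leibniz rule gives
$$\|\xi\psi(f-f')\|\le2+C_\eta\|f-f'\|_{W^{m-1,1}(\Omega\cap Q)}.$$
By compactness there are $f_1,\dots,f_N\in\mathcal A$ such that each
$f\in\mathcal A$ satisfies $\|\xi\psi(f-f_i)\|\le3$ for some $i$. If $r\le\eta/6$,
then
$$R_r(\psi f)=R_r(\psi f_i)+R_r(\xi\psi(f-f_i)).$$
By \eqref{e:R}, the second term has norm $\lesssim1$, and the first has norm at
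most $1$ for all $i$ when $r$ is small enough.
\end{proof}

\begin{lemma}\label{l:far}
Let $\Phi$ be a seminorm on $Y$ that is bounded by some multiple of the norm of
$W^{m-1,1}(\Omega\cap Q)$. Suppose that $\Phi(f)\le[f]_{\eta,\e}$ for all $f$.
Then there is $\eta'>0$ such that
$$\Phi(f)\le2\int_{\Omega\cap\{\eta'\le d<2\eta\}}|\nabla^mf|+2\e\|f\|,
\qquad f\in Y.$$
\end{lemma}

\begin{proof}
Otherwise there are $f_k\in Y$ with $\Phi(f_k)=1$ and
$$\int_{\Omega\cap\{1/k\le d<2\eta\}}|\nabla^mf_k|+\e\|f_k\|<\frac12.$$
We may assume that $f_k\to f$ in $W^{m-1,1}(\Omega\cap B)$ for every ball $B$.
Apply lower semicontinuity on $\Omega$ and on the sets
$\Omega\cap\{1/j<d<2\eta\}$, and let $j\to\infty$. We find that
$f\in BV^m(\Omega)$ and
$$|\nabla^mf|(\Omega\cap U_{2\eta})+\e\|f\|_{BV^m(\Omega)}\le\frac12.$$
Let $g_i\in Y$ be a strict approximation of $f$. Lower semicontinuity on
$\Omega\cap\{d>\eta\}$ shows that
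$$\limsup_i\int_{\Omega\cap U_\eta}|\nabla^mg_i|\le
|\nabla^mf|(\Omega\cap\{d\le\eta\}).$$
So $\limsup_i\Phi(g_i)\le\limsup_i[g_i]_{\eta,\e}\le1/2$. On the other hand,
$g_i-f_i\to0$ in $W^{m-1,1}(\Omega\cap Q)$, so $\Phi(g_i)\to1$. This is a
contradiction.
\end{proof}

\begin{prop}\label{p:loc}
There is a linear operator $E_\psi\colon Y\to W^{m,1}(\R^n)$ of norm $\lesssim1$
such that $E_\psi f=\psi f$ on $\Omega$.
\end{prop}

\begin{proof}
We choose decreasing sequences $\eta_k\to0$ and $r_k\to0$, in the order
$\eta_1,r_1,\eta_2,r_2,\dots$, starting with $\eta_1=1$ and $\eta_2=1/2$. We
always take $r_k\le\min\{\eta_k/3,r(\eta_k,2^{-k})\}$. Put
$$\Delta_0f=\psi f-R_{r_1}(\psi f),\qquad
\Delta_kf=R_{r_k}(\psi f)-R_{r_{k+1}}(\psi f)\quad(k\ge1).$$

Suppose that $k\ge1$ and that $r_{k+1}$ has been chosen. Consider the seminorm
$$\Phi_k(f)=\|\Delta_kf\|_{W^{m-1,1}(\Omega)}+
\|\nabla^m\Delta_kf-(\chi_{r_k}-\chi_{r_{k+1}})\psi\nabla^mf\|_{L_1(\Omega)}.$$
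The derivatives of $f$ of order $m$ cancel in this expression. So $\Phi_k$ is
bounded by a multiple, depending on $k$, of the norm of
$W^{m-1,1}(\Omega\cap Q)$. The function $\chi_{r_k}-\chi_{r_{k+1}}$ vanishes
outside $\{r_{k+1}\le d<\eta_k\}$. Lemma \ref{l:near} applies to both $r_k$ and
$r_{k+1}$, and gives $\Phi_k(f)\lesssim[f]_{\eta_k,2^{-k}}$. By Lemma \ref{l:far}
we can choose $\eta_{k+2}\le r_{k+1}/2$ so small that
$$\|\Delta_kf\|\lesssim\int_{\Omega\cap\{2\eta_{k+2}\le d<2\eta_k\}}|\nabla^mf|
+2^{-k}\|f\|,\qquad f\in Y,$$
with a constant independent of $k$. This completes the choice.

Each point belongs to at most two of these layers. Together with \eqref{e:R},
this gives
$$\sum_{k\ge0}\|\Delta_kf\|\lesssim\|f\|,\qquad\sum_{k\ge0}\Delta_kf=\psi f.$$
On $\Omega\cap U_r$ we have
$\psi f-R_r(\psi f)=\sum_i\varphi_i\pi_{\Omega\cap B_i}(\psi f)$, and only the
finitely many balls that meet $Q$ contribute. Hence the space $\Delta_k(Y)$
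satisfies the hypothesis of Lemma \ref{l:fin} with $\eta=r_{k+1}$. Let $L_k$ be
the resulting operator, and put $E_\psi f=\sum_{k\ge0}L_k\Delta_kf$. The series
converges absolutely in $W^{m,1}(\R^n)$, and its sum has the required properties.
\end{proof}

\begin{thm}\label{t:main}
For an open set $\Omega\subset\R^n$ and an integer $m\ge1$, the following are
equivalent:
\begin{enumerate}
\item[(1)] every function in $W^{m,1}(\Omega)$ is the restriction of a function
in $W^{m,1}(\R^n)$;
\item[(2)] there is a bounded linear extension operator
$E\colon W^{m,1}(\Omega)\to W^{m,1}(\R^n)$.
\end{enumerate}
If every $f$ has an extension of norm at most $M\|f\|$, then one can achieve
$\|E\|\le C(n,m,M)$.
\end{thm}

\begin{proof}
$(2)\Rightarrow(1)$ is obvious.

$(1)\Rightarrow(2)$. We may assume that $\partial\Omega\ne\emptyset$. A constant
$M$ exists by the open mapping theorem. Let $\widetilde\psi_i$ be the integer
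translates of a smooth compactly supported function that equals $1$ on the
support of $\psi_0$. Put
$$Ef=\sum_{i\in\Z^n}E_{\psi_i}(\widetilde\psi_if).$$
By Proposition \ref{p:loc}, the sum of the norms of the terms is
$\lesssim\sum_i\|\widetilde\psi_if\|\lesssim\|f\|$. On $\Omega$ we have
$Ef=\sum_i\psi_if=f$.
\end{proof}

\section{Remarks and open questions}

Together with \cite{hkt}, Theorem \ref{t:main} shows that for every
$1\le p<\infty$ and every $m$, the class of $W^{m,p}$-extension domains is the
same whether or not linearity is included in its definition.

The proof of Theorem \ref{t:ret} uses the regularity of $S$ only in Lemmas
\ref{l:link} and \ref{l:encl}.

\begin{que}
Does Theorem \ref{t:ret} hold, without property (2), for every union of cells
with bounded complement, with a constant that depends only on $n$?
\end{que}

In Lemmas \ref{l:near} and \ref{l:far} it was important that the norm of $Y$ is
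an integral over $\Omega$.

\begin{que}
Let $S$ be an arbitrary closed regular set. Is there a bounded linear extension
operator from the space of restrictions $W^{m,1}(\R^n)|S$, with the quotient
norm, to $W^{m,1}(\R^n)$?
\end{que}

The operator of \cite{tz} depends continuously on the domain.

\begin{que}
Can the operators in Theorem \ref{t:bv} be chosen so that $\Pi F$ depends
continuously, in $L_{1,\mathrm{loc}}$, on the compact $\theta$-regular set $S$?
Here the distance between two sets is the measure of their symmetric difference.
\end{que}

\end{document}
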